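\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ua}{\underline{a}}
\newcommand{\oa}{\overline{a}}

\title[Flat Bands in Two-Phase Isotropic Media]{Flat Bands and Perfectly Trapped Waves in Two-Phase Isotropic Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
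We prove that any two different isotropic, nonmagnetic, lossless dielectrics can be arranged so that Maxwell's equations have a nonzero compactly supported solution at a prescribed positive frequency. For two fluids in dimension $d\ge2$, the same is possible if and only if $d\ge3$ and the densities differ. Consequently, two-phase photonic and acoustic crystals of arbitrarily low contrast can have exactly flat bands. This gives a negative answer to the questions of absolute continuity of the spectrum and of unique continuation for bounded measurable scalar coefficients. The classical counterexamples require anisotropic materials. We first design a graded metascreen that emits no field, working in a reduced model whose constitutive relation does not depend on the frequency. We then realize the design exactly with the two materials by a convergent sequence of subwavelength perturbations.
\end{abstract}

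\maketitle

\section{Introduction}

The confinement of waves to a small region underlies the operation of cavities, filters, lasers and sensors. An open resonator normally loses energy by radiation, and much effort has gone into finding bound states in the continuum, for which this loss vanishes \cite{hsu}. Such states occur in infinite periodic screens; see \cite{hsu,AG}. For a bounded body they are usually regarded as impossible, unless a material parameter is zero or infinite \cite{hsu,silveirinha}. A related expectation is that a periodic medium with positive parameters cannot localize a wave, that is, it has no flat band \cite{kuchment01,kuchment16}. This paper shows that both expectations fail for mixtures of two ordinary materials when no regularity is imposed on the geometry.

\subsection{Problem statement and background}

Let $\Omega\subset\R^d$ be a measurable set. Material 2 occupies $\Omega$ and material 1 occupies its complement. All material parameters are positive scalars. For two fluids with densities $\rho_1,\rho_2$ and bulk moduli $\kappa_1,\kappa_2$, the pressure at frequency $\omega>0$ satisfies
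\begin{equation}\label{eq:acoustic}
\divg(\rho^{-1}\nabla u)+\omega^2\kappa^{-1}u=0\quad\text{in }\R^d .
\end{equation}
For two dielectrics with permittivities $\varepsilon_1,\varepsilon_2$ and permeability $1$, the electric field satisfies
\begin{equation}\label{eq:maxwell}
\curl\curl E=\omega^2\varepsilon E\quad\text{in }\R^3 .
\end{equation}
By a \emph{perfectly trapped mode} we mean a nonzero weak solution $u\in H^1(\R^d)$ or $E\in H(\curl,\R^3)$ with compact support. If $\Omega$ is periodic, we call $\omega$ a \emph{flat band} when it is a Bloch eigenfrequency for every quasi-momentum. Then $\omega^2$ is an eigenvalue of the operator in the whole space, and the spectrum is not absolutely continuous. The problem is to decide whether perfectly trapped modes and flat bands can occur.

Thomas \cite{thomas} excluded flat bands for periodic Schr\"odinger operators; see \cite{shen} for rough potentials. Morame \cite{morame} did so for the Maxwell operator with smooth scalar coefficients. Photonic crystals, however, are modeled by discontinuous coefficients, and their spectral theory is set up for bounded measurable $\varepsilon$. The surveys \cite{kuchment01,kuchment16} describe the absolute continuity problem and the role of smoothness in it. Similarly, perfectly trapped modes are excluded by unique continuation, which is known for bounded measurable coefficients in the plane \cite{alessandrini} and for suitably piecewise Lipschitz coefficients in three dimensions \cite{BCT}. This restriction carries over to the uniqueness theory for scattering by heterogeneous media \cite{BCT,GPS}.

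In the other direction, Pli\'s \cite{plis} and Miller \cite{miller} showed that unique continuation fails in dimension three for H\"older continuous \emph{matrix} coefficients. The results closest to ours are those of Filonov \cite{filonov}, who constructed a compactly supported eigenfunction, and hence a flat band, for such a coefficient, and of Demchenko \cite{demchenko}, who treated the Maxwell system with matrix-valued permittivity and permeability. These constructions rely on anisotropy. To our knowledge, the problem has remained open for scalar coefficients, and in particular for nonmagnetic photonic crystals.

Our approach resembles the design strategy of Ammari, Gao and Vrabac \cite{AGV}. They replace a coating of subwavelength inclusions by a reduced model built from static, frequency independent quantities. They then tune that model so that the outgoing wave cancels, and approach the tuned design by successive updates of the geometry. Their static quantity is a capacitance matrix, and their aim is a small reflection coefficient. We have to cancel the entire exterior field, and to do so exactly. We therefore allow structure on infinitely many scales and use the static response of a fine mixture. The asymptotic formulas of \cite{AGV} are not needed in the proofs.

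\subsection{Main results and outline}

Our main result is Theorem~\ref{thm:main}. It states that \eqref{eq:maxwell} has a perfectly trapped mode for some $\Omega$ if and only if $\varepsilon_1\neq\varepsilon_2$. For \eqref{eq:acoustic} with $d\ge2$, the necessary and sufficient condition is that $d\ge3$ and $\rho_1\ne\rho_2$. The contrast may be arbitrarily small, the frequency is arbitrary, and $\Omega$ is bounded.

Under the same conditions, every periodic two-phase medium acquires infinitely many flat bands after a modification inside one arbitrarily small ball per cell (Theorem~\ref{thm:flat}). For bubbles with density contrast $\delta\ll1$, the trapped mode can be subwavelength, with frequency of order $\sqrt\delta$ (Corollary~\ref{cor:sub}). Unique continuation also fails for the static equation with a scalar conductivity arbitrarily close to a constant (Corollary~\ref{cor:static}).

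Three ingredients come from earlier work. The transfer of a field between modes that oscillate in two different directions is the mechanism of \cite{plis,miller,filonov}. The set of static responses of a mixture is classical in optimal design, where it goes back to Raitums and to Murat and Tartar; see \cite{tartar}. Our iteration is a form of convex integration. This method was applied to isotropic conductivities in the plane in \cite{AFS}, and our use of localized plane waves follows \cite{DS}. We contribute a mode transfer with arbitrarily small anisotropy that keeps the permeability exactly equal to $1$, even after the screen is bent into a closed shell. We also give an exact two-phase realization at positive frequency that preserves the support of the field. All three ingredients are proved in the form in which we use them.

Section~\ref{sec:prelim} introduces the reduced model. In Section~\ref{sec:screen}, we construct the nonradiating metascreen, and in Section~\ref{sec:real} we realize it with two materials. The main results are derived in Section~\ref{sec:main}. Two elementary lemmas are proved in the appendix.

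\section{Preliminaries}\label{sec:prelim}

In this section, we write the two problems in a common form and define the reduced model. All fields are real valued.

\subsection{A common formulation}

In the acoustic case, set $a_i=1/\rho_i$ and $b_i=1/\kappa_i$. In the Maxwell case, set $d=3$ and $a_i=\varepsilon_i$. Until Section~\ref{sec:main}, we assume that $d\ge3$ and $a_1\neq a_2$. For a volume fraction $\theta\in[0,1]$ of material 2, let
\[
\oa(\theta)=(1-\theta)a_1+\theta a_2,\qquad
\ua(\theta)=\Big(\frac{1-\theta}{a_1}+\frac{\theta}{a_2}\Big)^{-1},\qquad
b(\theta)=(1-\theta)b_1+\theta b_2 .
\]
For $0<\theta<1$, we have $0<\oa-\ua\le C\theta(1-\theta)$. We consider a field $E$, a flux $J$ and an auxiliary field $w$, related by
\begin{equation}\label{eq:system}
\begin{cases}
E=\nabla w,\quad \divg J+\omega^2b(\theta)w=0 &\text{in the acoustic case},\\
w=\curl E,\quad \curl w=\omega^2J &\text{in the Maxwell case}.
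\end{cases}
\end{equation}
If $\theta$ is the characteristic function of $\Omega$ and $J=\oa(\theta)E$, then \eqref{eq:system} is \eqref{eq:acoustic} with $u=w$, or \eqref{eq:maxwell}. For compactly supported square integrable solutions of \eqref{eq:system}, integration by parts gives, respectively,
\begin{equation}\label{eq:energy}
\int E\cdot J=\omega^2\int b(\theta)w^2
\qquad\text{and}\qquad
\int E\cdot J=\omega^{-2}\int|w|^2 .
\end{equation}

\subsection{The reduced model}

We replace the constitutive relation by the condition that $(\theta,E,J)$ belongs to the open set
\[
\U=\big\{(\theta,E,J)\in(0,1)\times\R^d\times\R^d:\ (J-\ua(\theta)E)\cdot(J-\oa(\theta)E)<0\big\}.
\]
This set does not depend on $\omega$. The condition says that $E\ne0$ and that $J$ lies in the open ball with diameter $[\ua E,\oa E]$. In particular, on $\U$,
\begin{equation}\label{eq:ball}
E\cdot J\ge\min(a_1,a_2)|E|^2,\qquad |J|\le\max(a_1,a_2)|E|,\qquad |J-\oa(\theta)E|\le C\theta(1-\theta)|E| .
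\end{equation}

\begin{definition}\label{def:relaxed}
Let $O\subset\R^d$ be bounded and open. A \emph{relaxed mode} on $O$ at frequency $\omega$ is a distributional solution $(\theta,E,J,w)$ of \eqref{eq:system} in $\R^d$ such that
\begin{enumerate}
\item[(i)] $\theta:\R^d\to(0,1)$ is smooth;
\item[(ii)] $E,J,w$ are continuous in $\R^d$, smooth in $O$, and zero almost everywhere outside $O$;
\item[(iii)] $w\not\equiv0$, and $(\theta,E,J)\in\U$ at every point of $O$.
\end{enumerate}
\end{definition}

In a static laminate, the jump of the field is normal to the layers and the jump of the flux is tangential. The next lemma shows that every state in $\U$ can be moved a definite distance by such a pair of jumps. It is proved in Appendix~\ref{app:segment}.

\begin{lemma}\label{lem:segment}
There is a constant $c_1=c_1(a_1,a_2)>0$ with the following property. For every $z=(\theta,E,J)\in\U$, there are $p,q\in\R^d$ with $p\cdot q=0$ such that
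\[
z+s(1,p,q)\in\U\qquad\text{for }|s|\le c_1\theta(1-\theta).
\]
\end{lemma}

\section{Design of a nonradiating metascreen}\label{sec:screen}

In this section, we construct compactly supported solutions of the normalized system
\begin{equation}\label{eq:normalized}
\begin{cases}
E=\nabla w,\quad \divg J+w=0 &\text{in the acoustic case},\\
w=\curl E,\quad \curl w=J &\text{in the Maxwell case},
\end{cases}
\end{equation}
for which $|J-E|\le\eta|E|$, with $\eta$ as small as we wish. We write $x=(x_1,\dots,x_{d-1},t)$ and denote the standard basis by $\e_1,\dots,\e_d$.

\subsection{Modal fields}

The two problems have modes of the same form.

\begin{lemma}\label{lem:mode}
Let $k>1$, $\gamma=\sqrt{k^2-1}$ and $i\in\{1,2\}$. Set $m=k$ in the acoustic case and $m=\gamma^2/k$ in the Maxwell case. For every smooth profile $f(t)$, the fields
\begin{equation}\label{eq:mode}
E=-mf\sin(kx_i)\,\e_i+f'\cos(kx_i)\,\e_d,\qquad
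J=E-\frac{f''-\gamma^2f}{k}\sin(kx_i)\,\e_i
\end{equation}
solve \eqref{eq:normalized}, with $w=f\cos(kx_i)$ and $w=k^{-1}f'\sin(kx_i)\,\e_3\times\e_i$, respectively.
\end{lemma}

\begin{proof}
In the acoustic case, $E=\nabla w$ and $\divg J=(\gamma^2-k^2)f\cos(kx_i)=-w$. In the Maxwell case, $E=\nabla(f\cos(kx_i))+k^{-1}f\sin(kx_i)\e_i$. This gives $\curl E=w$ and
\[
\curl w=-k^{-1}f''\sin(kx_i)\,\e_i+f'\cos(kx_i)\,\e_3=J. \qedhere
\]
\end{proof}

Since $m\ge\gamma^2/k$ in both cases, \eqref{eq:mode} shows that, wherever $f>0$,
\begin{equation}\label{eq:defect}
|J-E|\le\Big|\frac{f''}{\gamma^2f}-1\Big|\,|E\cdot\e_i| .
\end{equation}

\subsection{The planar screen}

The screen consists of a weakly guiding core with a graded coating on each side. Each layer of the coating passes the field to a mode that decays slightly faster than the previous one. The layers have finite total thickness.

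\begin{proposition}\label{prop:planar}
For every $\eta\in(0,1)$, there are $L,T>0$ and a smooth solution of \eqref{eq:normalized} in $\R^{d-1}\times(-T,T)$, $L$-periodic in $x_1,\dots,x_{d-1}$, such that
\begin{enumerate}
\item[(i)] $|J-E|\le\eta|E|$, the zero set of $E$ has measure zero, and $w\not\equiv0$;
\item[(ii)] $E$, $J$ and $w$ tend to zero uniformly as $|t|\to T$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $\sigma=\eta/10$. Fix a smooth, positive, even function $h_*$ with $h_*(s)=e^{-|s|}$ for $|s|\ge1/2$, and let $C_0=\sup|h_*''|/h_*$. Choose $\gamma_*>0$ with $16(C_0+1)\gamma_*^2\le\eta$.

\emph{Step 1: the wave numbers.} For an integer $N_0$ and $n\ge0$, let $k_n$ be the smallest multiple of $1/N_0$ that is at least $(1+\gamma_*^2(1-\sigma)^{-2n})^{1/2}$. Put $\gamma_n=\sqrt{k_n^2-1}$. As $N_0\to\infty$, we have $\gamma_n(1-\sigma)^n\to\gamma_*$ uniformly in $n$. We fix $N_0$ so that
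\begin{equation}\label{eq:gamma}
\gamma_0\le2\gamma_*,\qquad 1-2\sigma\le\gamma_{n-1}/\gamma_n\le1-\sigma/2\quad(n\ge1),
\end{equation}
and set $L=2\pi N_0$. With $c_0=\gamma_0/k_0$, we have $c_0\le\gamma_n/k_n\le1$ for all $n$. By \emph{mode $n$} we mean the fields of Lemma~\ref{lem:mode} with $k=k_n$ and $i=i_n$, where $i_n=1$ for even $n$ and $i_n=2$ for odd $n$.

\emph{Step 2: the core.} Let $t_1=1/\gamma_0$ and $h(t)=h_*(\gamma_0t)$. Then
\begin{equation}\label{eq:h}
|h''|+\gamma_0^2h\le(C_0+1)\gamma_0^2h\le\eta h/4 .
\end{equation}
In the acoustic case, we use mode $0$ with profile $h$ for $|t|\le t_1$. By \eqref{eq:mode} and \eqref{eq:h}, it satisfies $|J-E|\le\eta|E\cdot\e_1|$.

In the Maxwell case, choose $g\in C_c^\infty(-t_1,t_1)$ with $g=1$ for $|t|\le t_1/2$. For a small $\nu>0$ and $|t|\le t_1$, we set
\[
E=\frac{\gamma_0}{k_0}h'\sin(k_0x_1)\,\e_1+\nu g\sin(k_0x_1)\,\e_2-\frac{\gamma_0}{k_0^2}(h+h'')\cos(k_0x_1)\,\e_3 .
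\]
With $w=\curl E$ and $J=\curl w$, a direct computation gives
\[
J-E=\nu(\gamma_0^2g-g'')\sin(k_0x_1)\,\e_2+\frac{\gamma_0}{k_0^2}(h''-\gamma_0^2h)\cos(k_0x_1)\,\e_3 .
\]
By \eqref{eq:h}, the second term has length at most $\frac\eta2|E\cdot\e_3|$. For $|t|\le t_1/2$, the first has length $\gamma_0^2|E\cdot\e_2|\le\frac\eta2|E|$. For $t_1/2\le|t|\le t_1$, we have $h'\ne0$, so $|E|$ has a positive lower bound independent of $\nu$. Hence $|J-E|\le\eta|E|$ in the whole core if $\nu$ is small. Because of the component along $\e_2$, the field $E$ has no zeros in the core.

In both cases, the solution near $t=t_1$ is mode $0$ with profile $A_1e^{-\gamma_0(t-t_1)}$, where $A_1=e^{-1}$.

\emph{Step 3: the coating.} Let $M\ge6$ be a constant to be chosen, and define
\[
t_{n+1}=t_n+5M/\gamma_n,\qquad T=\lim_{n\to\infty}t_n .
\]
By \eqref{eq:gamma}, $T$ is finite. Fix a smooth function $\zeta$ with $0\le\zeta'\le2$ that equals $0$ near $(-\infty,0]$ and $1$ near $[1,\infty)$. In layer $n\ge1$, given by $t_n\le t\le t_{n+1}$, we use the variable $s=\gamma_n(t-t_n)/M\in[0,5]$. Given $A_n>0$, set
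\[
F^-=A_ne^{-\gamma_{n-1}(t-t_n)},\qquad
F^+=F^-|_{s=2}\,\exp\Big(-M\int_2^s r(s')\,ds'\Big),\qquad
A_{n+1}=F^+|_{s=5},
\]
where $r(s)=1-3\sigma+3\sigma\zeta(s-4)$. In this layer, the solution is the sum of
\[
\text{mode $n-1$ with profile }(1-\zeta(s-3))F^-
\qquad\text{and}\qquad
\text{mode $n$ with profile }\zeta(s)F^+ .
\]
Near $t=t_{n+1}$, only mode $n$ is present, and its profile is $A_{n+1}e^{-\gamma_n(t-t_{n+1})}$. The layers therefore join smoothly. From \eqref{eq:gamma}, we obtain
\begin{equation}\label{eq:amplitudes}
e^{-5M}A_n\le F^\pm\le A_n,\qquad A_{n+1}\le e^{-M}A_n,\qquad \gamma_{n+1}\le2\gamma_n .
\end{equation}
Thus $E,J,w$ are $O(\gamma_nA_n)$ in layer $n$, and $\gamma_nA_n\to0$.

For $t\le-t_1$, let $S$ be the reflection $t\mapsto-t$. We set $w(x)=w(Sx)$ and $J(x)=SJ(Sx)$ in the acoustic case, and $E(x)=-SE(Sx)$ in the Maxwell case. These definitions preserve \eqref{eq:normalized} and agree with the core near $t=-t_1$. This proves (ii).

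\emph{Step 4: the estimate in the coating.} Differentiating in $t$, we find
\begin{equation}\label{eq:rates}
(F^-)''=\gamma_{n-1}^2F^-,\qquad
\Big|\frac{(F^+)''}{\gamma_n^2F^+}-1\Big|=\Big|r^2-1-\frac1M\frac{dr}{ds}\Big|\le7\sigma .
\end{equation}
Suppose first that $s\in[1,3]\cup[4,5]$. Then mode $n-1$ contributes neither to $J-E$ nor to $E\cdot\e_{i_n}$. Hence \eqref{eq:defect} gives $|J-E|\le7\sigma|E\cdot\e_{i_n}|$. This is where two horizontal directions are needed.

For $s\in[0,1]\cup[3,4]$, one of the two modes is being cut off. Denote its fields by $E^c,J^c$ and those of the other mode by $E^u,J^u$. Let $F^c,F^u\in\{F^-,F^+\}$ be the corresponding profiles before the cutoff. For $0\le s\le4$,
\[
F^+/F^-=\exp\big(M(\gamma_{n-1}/\gamma_n-1+3\sigma)(s-2)\big),
\]
so \eqref{eq:gamma} yields $F^c\le e^{-M\sigma}F^u$. Moreover, \eqref{eq:mode} gives
\begin{equation}\label{eq:dominant}
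|E^u|\ge\tfrac14c_0\gamma_nF^u,\qquad |E^c|+|J^c|\le Cc_0^{-1}\gamma_nF^c,
\end{equation}
where $C$ depends only on $\zeta$. We fix $M$ so large that $|E^c|+|J^c|\le\sigma|E^u|$. By \eqref{eq:defect} and \eqref{eq:rates}, we also have $|J^u-E^u|\le7\sigma|E^u|$. Therefore
\begin{equation}\label{eq:cutzone}
|E|\ge(1-\sigma)|E^u|,\qquad |J-E|\le8\sigma|E^u|\le\eta|E| .
\end{equation}
Finally, every zero of $E$ satisfies $\sin(k_nx_{i_n})=0$ for some $n$, and $w\not\equiv0$ in the core. This proves (i).
\end{proof}

\subsection{Closing the screen}

To obtain compact support, we wrap the screen around a large torus. The following lemma is proved in Appendix~\ref{app:embedding}.

\begin{lemma}\label{lem:embedding}
Given $L,T,\tau>0$, there are positive integer multiples $L_1,\dots,L_{d-1}$ of $L$ and a smooth embedding $\Phi$ of $\prod_{j=1}^{d-1}(\R/L_j\Z)\times[-T,T]$ into $\R^d$ such that
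\[
|\det D\Phi|=1,\qquad |D\Phi^\top D\Phi-I|\le\tau,\qquad |D^2\Phi|\le\tau .
\]
\end{lemma}

A change of variables preserves the acoustic system, but it changes the permeability in the Maxwell system. The resulting error must be absorbed in $J$, and it must be small relative to $|E|$ even near the zeros of $E$. For this reason, we make the embedding rigid near those zeros.

\begin{proposition}\label{prop:closed}
For every $\eta\in(0,1)$, there are a bounded open set $O\subset\R^d$ and a solution of \eqref{eq:normalized} in $\R^d$ that satisfies Definition~\ref{def:relaxed}(ii), such that $w\not\equiv0$ and
\[
E\ne0,\qquad |J-E|\le\eta|E|\qquad\text{in }O .
\]
\end{proposition}

\begin{proof}
Let $(E_0,J_0,w_0)$ be the solution constructed in Proposition~\ref{prop:planar} with $\eta/2$ in place of $\eta$. Let $\Phi$ be given by Lemma~\ref{lem:embedding} for a small $\tau$, and let $\Sigma=\Phi(\{|t|<T\})$. In this proof, the constants $c,C>0$ may depend on the planar screen, but not on $n$ or $\tau$.

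\emph{The acoustic case.} In $\Sigma$, define
\[
w\circ\Phi=w_0,\qquad E\circ\Phi=D\Phi^{-\top}E_0,\qquad J\circ\Phi=D\Phi\,J_0 .
\]
Since $\Phi$ preserves volume, these fields solve \eqref{eq:normalized} in $\Sigma$. At each point, $D\Phi$ is within $C\tau$ of an orthogonal matrix. Hence $|J-E|\le(\eta/2+C\tau)|E|$.

\emph{The Maxwell case.} In each layer $n$, on either side of the core, consider the points $y$ with $s=2$ and $k_jy_{i_j}\in\pi\Z$ for $j=n-1,n$. Around each of them, define the boxes
\begin{align*}
B_y&=\{\,k_j|x_{i_j}-y_{i_j}|<1\ \text{for }j=n-1,n,\quad 0<s<4\,\},\\
B'_y&=\{\,k_j|x_{i_j}-y_{i_j}|<\tfrac12\ \text{for }j=n-1,n,\quad \tfrac12<s<\tfrac72\,\}.
\end{align*}
The boxes $B_y$ are pairwise disjoint, and their sides are comparable to $1/k_n$.

We claim that $|E_0|\ge c\gamma_nA_n$ in layer $n$ outside the boxes $B_y'$. For $s\in[1,3]$, at least one of the two factors $|\sin(k_jx_{i_j})|$ is at least $\sin\frac12$. The corresponding horizontal component gives the bound, by \eqref{eq:amplitudes}. For $s\in[0,1]\cup[3,4]$, the bound follows from \eqref{eq:dominant} and \eqref{eq:cutzone}. For $s\in[4,5]$, only mode $n$ is present, and it satisfies the first bound in \eqref{eq:dominant}. This proves the claim. Lemma~\ref{lem:mode} also gives $k_n|w_0|+|\nabla w_0|\le C\gamma_nA_n$. Therefore
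\begin{equation}\label{eq:lower}
k_n|w_0|+|\nabla w_0|\le C|E_0|\qquad\text{in layer $n$, outside the boxes }B'_y .
\end{equation}
Since $E_0$ has no zeros in the core, \eqref{eq:lower} also holds there, with $n=0$.

Choose $\varphi_y\in C_c^\infty(B_y)$ equal to $1$ on $B_y'$, with $|D^l\varphi_y|\le Ck_n^l$ for $l\le2$. Choose an orthogonal matrix $Q_y$ with $|Q_y-D\Phi(y)|\le C\tau$, and set
\[
\Psi=\Phi+\sum_y\varphi_y(\Phi_y-\Phi),\qquad \Phi_y(x)=\Phi(y)+Q_y(x-y).
\]
On $B_y$, we have $|\Phi_y-\Phi|\le C\tau/k_n$ and $|D\Phi_y-D\Phi|\le C\tau$. It follows that
\begin{equation}\label{eq:Psi}
|D\Psi-D\Phi|\le C\tau,\qquad |D^2\Psi|\le C\tau k_n\quad\text{in layer }n .
\end{equation}
We can write $\Psi=(\mathrm{id}+v)\circ\Phi$, where $v$ is a sum of smooth maps with disjoint compact supports in $\Sigma$ and derivatives bounded by $C\tau$. The sum is locally finite in $\Sigma$, and $v$ is $C\tau$-Lipschitz on $\R^3$. For small $\tau$, the map $\mathrm{id}+v$ is thus a homeomorphism of $\R^3$ that fixes every point outside $\Sigma$. Hence $\Psi$ is a diffeomorphism of $\{|t|<T\}$ onto $\Sigma$.

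In $\Sigma$, define $E\circ\Psi=D\Psi^{-\top}E_0$, $w=\curl E$ and $J=\curl w$. The transformation rule for the curl gives $w\circ\Psi=(\det D\Psi)^{-1}D\Psi\,w_0$. A second application gives
\[
D\Psi^\top(J\circ\Psi)=\Gamma\curl(\Gamma w_0),\qquad \Gamma=\frac{D\Psi^\top D\Psi}{|\det D\Psi|}.
\]
On each $B'_y$, we have $\Gamma=I$, so the right-hand side equals $J_0$. Elsewhere, \eqref{eq:lower} and \eqref{eq:Psi} yield
\[
|\Gamma\curl(\Gamma w_0)-J_0|\le C\big(|\Gamma-I||\nabla w_0|+|\nabla\Gamma||w_0|\big)\le C\tau|E_0| .
\]
Once again, $|J-E|\le(\eta/2+C\tau)|E|$ in $\Sigma$.

\emph{Extension by zero.} In both cases, fix $\tau$ so small that $C\tau\le\eta/2$. The fields $E,J,w$ tend to zero uniformly at the smooth boundary $\partial\Sigma$, and we extend them by zero. Multiply them by a cutoff function that passes from $0$ to $1$ within distance $\ell$ of $\partial\Sigma$. The gradient of the cutoff is bounded in $L^1$, so the resulting errors in \eqref{eq:normalized} tend to zero in $L^1$ as $\ell\to0$. Thus \eqref{eq:normalized} holds in $\R^d$. It remains to take $O=\{x\in\Sigma:E(x)\ne0\}$, which has full measure in $\Sigma$.
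\end{proof}

\section{Realization of the reduced model by two materials}\label{sec:real}

In this section, we turn a relaxed mode into a perfectly trapped mode with the same frequency. The objective functional
\[
\mathcal{I}(\theta)=\int_O\theta^2(1-\theta)^2\,dx
\]
vanishes exactly for two-phase designs. We drive it to zero while keeping \eqref{eq:system} exact at every step.

\subsection{Subwavelength perturbations}

A perturbation on a scale much smaller than the wavelength is static to leading order. The terms that involve the frequency can then be corrected locally.

\begin{lemma}\label{lem:step}
Let $(\theta,E,J,w)$ be a relaxed mode on $O$. For all large $N$, there are relaxed modes $(\theta^N,E^N,J^N,w^N)$ on $O$, at the same frequency, such that $w^N\to w$ uniformly, $\theta^N\rightharpoonup\theta$ weakly in $L^2(O)$, and
\[
\|\theta^N-\theta\|_{L^2(O)}^2\ge\frac{c_1^2}{64}\,\mathcal{I}(\theta).
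\]
\end{lemma}

\begin{proof}
Write $z=(\theta,E,J)$. For $y\in O$, let $p,q$ be given by Lemma~\ref{lem:segment} at $z(y)$, and put $r_y=c_1\theta(y)(1-\theta(y))$. Since $\U$ is open, every sufficiently small ball $B$ centered at $y$ satisfies $\overline B\subset O$ and
\begin{equation}\label{eq:room}
z(x)+s(1,p,q)\in\U,\qquad c_1\theta(x)(1-\theta(x))\le2r_y\qquad(x\in\overline B,\ |s|\le r_y).
\end{equation}
By Vitali's covering theorem, finitely many disjoint balls of this kind carry at least half of the integral $\mathcal I(\theta)$. We perturb the mode separately in each of them.

Fix one such ball $B$. Choose $\psi\in C_c^\infty(B)$ with $0\le\psi\le r_y$ and $\int\psi^2\ge r_y^2|B|/2$. Since $p\cdot q=0$, there is a unit vector $\xi$ with $p=(p\cdot\xi)\xi$ and $q\cdot\xi=0$. Let $\alpha=N\xi\cdot x+\phi$, where the constant phase $\phi$ may depend on $N$. We shall construct increments in $C_c^\infty(B)$, marked by a dot, that preserve \eqref{eq:system} and satisfy, uniformly in $B$,
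\begin{equation}\label{eq:increments}
\dot\theta=\psi\sin\alpha,\qquad (\dot E,\dot J)=(p,q)\,\psi\sin\alpha+O(N^{-1}),\qquad \dot w=O(N^{-1}).
\end{equation}

In the Maxwell case, we take $\phi=0$ and
\[
\dot E=-N^{-1}(p\cdot\xi)\nabla(\psi\cos\alpha)+\omega^2N^{-2}q\,\psi\sin\alpha,\qquad
\dot w=\curl\dot E,\qquad \dot J=\omega^{-2}\curl\dot w .
\]
Then \eqref{eq:increments} follows from $-\xi\times(\xi\times q)=q$.

In the acoustic case, we take
\[
\dot w=-N^{-1}(p\cdot\xi)\psi\cos\alpha,\qquad \dot E=\nabla\dot w,\qquad \dot J=q\,\psi\sin\alpha-W .
\]
The system \eqref{eq:system} is preserved provided that
\[
\divg W=G:=(q\cdot\nabla\psi)\sin\alpha+\omega^2\big[b(\theta+\dot\theta)(w+\dot w)-b(\theta)w\big].
\]
Since $b$ is affine, $G=g_1\sin\alpha+g_2\cos\alpha+g_3\sin2\alpha$, with functions $g_l\in C_c^\infty(B)$ that do not depend on $\phi$. Here $g_1$ does not depend on $N$, and $g_2,g_3=O(N^{-1})$. The integral $\int_BG\,dx$ is a real trigonometric polynomial in $\phi$ with mean zero, so we can choose $\phi$ for which it vanishes.

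Set $W_1=-N^{-1}g_1\xi\cos\alpha$. Then $G-\divg W_1$ belongs to $C_c^\infty(B)$, has integral zero, and is $O(N^{-1})$. Bogovskii's formula \cite[Section III.3]{galdi} solves $\divg W_2=F$ with $W_2\in C_c^\infty(B)$ for every $F\in C_c^\infty(B)$ of integral zero. Its kernel is bounded by $C_B|x-x'|^{1-d}$, so $\|W_2\|_\infty\le C'_B\|F\|_\infty$. We apply it to $F=G-\divg W_1$ and take $W=W_1+W_2=O(N^{-1})$. This proves \eqref{eq:increments}.

The states in \eqref{eq:room} form a compact subset of $\U$. Hence the perturbed fields form a relaxed mode for large $N$. By the Riemann--Lebesgue lemma, $\theta^N\rightharpoonup\theta$ and
\[
\lim_{N\to\infty}\|\theta^N-\theta\|^2_{L^2(O)}=\frac12\sum_B\int\psi^2\ge\frac14\sum_Br_y^2|B|\ge\frac{c_1^2}{32}\,\mathcal I(\theta).
\]
Since $\mathcal I(\theta)>0$, the lemma follows.
\end{proof}

\subsection{Convergence of the design iteration}

We now apply Lemma~\ref{lem:step} repeatedly.

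\begin{proposition}\label{prop:real}
Suppose that there is a relaxed mode on $O$ at frequency $\omega$. Then there is a measurable set $\Omega\subset O$ for which \eqref{eq:acoustic}, respectively \eqref{eq:maxwell}, has a perfectly trapped mode at frequency $\omega$. The mode vanishes almost everywhere outside $O$, and $u$, respectively $\curl E$, is continuous.
\end{proposition}

\begin{proof}
Let $(\theta_0,E_0,J_0,w_0)$ be the given mode. Unmarked norms and inner products are those of $L^2(O)$. By taking $N$ large at each application of Lemma~\ref{lem:step}, we obtain relaxed modes $(\theta_n,E_n,J_n,w_n)$ whose increments $v_n=\theta_n-\theta_{n-1}$ satisfy
\begin{gather*}
\|v_n\|^2\ge\frac{c_1^2}{64}\mathcal I(\theta_{n-1}),\qquad
|\langle v_n,v_l\rangle|\le4^{-n}\quad(1\le l<n),\\
\|w_n-w_{n-1}\|_\infty\le2^{-n-1}\|w_0\|_\infty .
\end{gather*}
In particular, $w_n$ converges uniformly to a continuous $w\not\equiv0$. For $0\le j<l$, we have
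\[
\Big|\,\|\theta_l-\theta_j\|^2-\sum_{n=j+1}^l\|v_n\|^2\Big|\le2\sum_{n>j}n4^{-n}.
\]
Taking $j=0$ and using $0<\theta_n<1$, we see that $\sum\|v_n\|^2<\infty$. The same inequality then shows that $\theta_n$ converges strongly in $L^2(O)$. Since $\mathcal I(\theta_n)\to0$, the limit is the characteristic function $\chi$ of a measurable set $\Omega\subset O$.

By \eqref{eq:energy} and \eqref{eq:ball}, the fields $E_n$ and $J_n$ are bounded in $L^2$. Along a subsequence, they converge weakly to fields $E$ and $J$ that vanish almost everywhere outside $O$. The last bound in \eqref{eq:ball} gives
\[
\|J_n-\oa(\chi)E_n\|_{L^1(O)}\le C\big(\mathcal I(\theta_n)^{1/2}+\|\theta_n-\chi\|\big)\|E_n\|\longrightarrow0,
\]
so $J=\oa(\chi)E$. In the acoustic case, we also have $b(\theta_n)w_n\to b(\chi)w$ in $L^2(\R^d)$. We may therefore pass to the limit in \eqref{eq:system} in the sense of distributions on $\R^d$. The limit solves \eqref{eq:acoustic} or \eqref{eq:maxwell}, and it is nonzero because $w\not\equiv0$.
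\end{proof}

\section{Trapped modes and flat bands}\label{sec:main}

In this section, we combine the two constructions and derive the spectral consequences.

\subsection{Perfectly trapped modes}

We can now characterize the pairs of materials that are able to trap a wave.

\begin{theorem}\label{thm:main}
Let the positive parameters of the two materials be given.
\begin{enumerate}
\item[(i)] Equation \eqref{eq:maxwell} has a perfectly trapped mode for some measurable $\Omega$ and some $\omega>0$ if and only if $\varepsilon_1\ne\varepsilon_2$.
\item[(ii)] Let $d\ge2$. Equation \eqref{eq:acoustic} has a perfectly trapped mode for some measurable $\Omega$ and some $\omega>0$ if and only if $d\ge3$ and $\rho_1\ne\rho_2$.
\end{enumerate}
When these conditions hold, there is $R>0$, depending only on $d$ and the materials, such that for every $\omega>0$ both $\Omega$ and the support of the mode can be chosen inside a ball of radius $R/\omega$.
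\end{theorem}

\begin{proof}
Suppose that $d\ge3$ and $a_1\ne a_2$. Choose $a_*>0$ and $\eta\in(0,1)$ with
\begin{equation}\label{eq:matching}
\ua(\tfrac12)<(1-\eta)a_*<(1+\eta)a_*<\oa(\tfrac12).
\end{equation}
Let $O$ and $(E,J,w)$ be given by Proposition~\ref{prop:closed}. In $O$, the vector $a_*J$ lies in the closed ball with center $a_*E$ and radius $\eta a_*|E|$. By \eqref{eq:matching}, this ball is contained in the open ball with diameter $[\ua(\frac12)E,\oa(\frac12)E]$. Hence $(\frac12,E,a_*J,w)$ is a relaxed mode at the frequency $\omega_*$ given by
\begin{equation}\label{eq:frequency}
\omega_*^2=a_*/b(\tfrac12)\quad\text{in the acoustic case},\qquad
\omega_*^2=1/a_*\quad\text{in the Maxwell case}.
\end{equation}
Proposition~\ref{prop:real} yields a perfectly trapped mode at this frequency. A dilation by the factor $\omega_*/\omega$ gives every other frequency, together with the bound on the support.

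We turn to necessity. If $\varepsilon_1=\varepsilon_2$, then $\divg E=0$ and $E$ solves a Helmholtz equation with constant coefficients. It is therefore analytic and cannot have compact support unless it is zero. If $d=2$, a solution of $\divg(a\nabla u)+Vu=0$ with $a$, $a^{-1}$ and $V$ bounded and $a>0$ vanishes identically once it vanishes on an open set \cite{alessandrini}. If $d\ge3$ and $\rho_1=\rho_2$, then $u\in H^2$ and $|\Delta u|\le C|u|$, and the same conclusion holds by \cite{JK}.
\end{proof}

\begin{remark}
A perfectly trapped mode satisfies every radiation condition. Thus $\omega^2$ is an eigenvalue embedded in the continuous spectrum, and the scattering problem for the bounded body $\Omega$ does not have a unique solution at that frequency. The mode also remains a solution if the medium is changed in any way outside its support.
\end{remark}

\subsection{Flat bands}

The last observation lets us insert trapped modes into any crystal.

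\begin{theorem}\label{thm:flat}
Assume that $\varepsilon_1\ne\varepsilon_2$ in the Maxwell case, and that $d\ge3$ and $\rho_1\ne\rho_2$ in the acoustic case. Let $\Omega_0$ be a measurable $\Z^d$-periodic set, and let $B\subset(0,1)^d$ be a ball. Then there is a measurable $\Z^d$-periodic set $\Omega$, equal to $\Omega_0$ outside $B+\Z^d$, whose medium has flat bands $\omega_j\to\infty$. Each $\omega_j^2$ is an eigenvalue of infinite multiplicity. In particular, the spectrum is not absolutely continuous.
\end{theorem}

\begin{proof}
Choose disjoint balls $B_j\subset B$ with radii $r_j\to0$, and set $\omega_j=R/r_j$. In $B_j$ and its lattice translates, replace the medium by the one that Theorem~\ref{thm:main} provides for $\omega_j$. Let $U_j$ be the trapped mode in $B_j$. Its lattice translates are eigenfunctions with disjoint supports. For every $\beta\in\R^d$, the sum $\sum_{n\in\Z^d}e^{\mathrm{i}\beta\cdot n}U_j(x-n)$ is a nonzero Bloch solution with quasi-momentum $\beta$.
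\end{proof}

\begin{remark}
The same argument places flat bands at any finite set of positive frequencies, provided that the period is large enough. The conditions on the materials are necessary. If $\varepsilon_1=\varepsilon_2$, the medium is homogeneous. If $\rho_1=\rho_2$, an eigenfunction of \eqref{eq:acoustic} would be an $L^2$ eigenfunction of $-\Delta+V$ with $V$ real, bounded and periodic. Such operators have purely absolutely continuous spectrum \cite{thomas,shen}.
\end{remark}

\subsection{The subwavelength and static regimes}

Consider bubbles with $\rho_2=\delta\rho_1$, and let $v_i=\sqrt{\kappa_i/\rho_i}$ be the wave speeds. For finitely many smooth bubbles per cell of a screen, \cite{AGV} gives resonances of order $\sqrt\delta$ with a radiative correction at order $\delta$. With a rough geometry, a bounded cluster can resonate at the same order without any radiation.

\begin{corollary}\label{cor:sub}
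Let $d\ge3$. There is a constant $K_d$, depending only on $d$, with the following property. For every $\delta<1/9$, some measurable subset $\Omega$ of the unit ball has a perfectly trapped mode, supported in that ball, at the frequency
\[
\omega=K_d\,v_2\sqrt\delta\,\big(1+\delta v_2^2/v_1^2\big)^{-1/2}.
\]
\end{corollary}

\begin{proof}
Here $a_2=a_1/\delta$, so $\ua(\frac12)<2a_1$ and $\oa(\frac12)>5a_1$. Thus \eqref{eq:matching} holds with $a_*=4a_1$ and $\eta=1/4$. The closure of the corresponding set $O$ lies in a ball whose radius $R_d$ depends only on $d$. After scaling this ball to the unit ball, \eqref{eq:frequency} gives $\omega^2=8a_1R_d^2/(b_1+b_2)$. Since $b_1=a_1/v_1^2$ and $b_2=a_1/(\delta v_2^2)$, the claim holds with $K_d=\sqrt8\,R_d$.
\end{proof}

Finally, we deduce the failure of unique continuation for the isotropic conductivity equation.

\begin{corollary}\label{cor:static}
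Let $d\ge3$ and $\eta>0$. There are a ball $B\subset\R^d$, a measurable scalar function $\tilde a$ with $1\le\tilde a\le1+\eta$, and a nonzero solution $v\in H^1(B)$ of $\divg(\tilde a\nabla v)=0$ that vanishes on a nonempty open subset of $B$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $a_1=1$, $a_2=1+\eta/2$ and $b_1=b_2=\omega=1$. We obtain a coefficient $a$ and a continuous, compactly supported $u\not\equiv0$ with $\divg(a\nabla u)+u=0$. Let $B$ be a ball of small radius $r$ centered at a boundary point of the support of $u$. Then $u$ vanishes on an open subset of $B$, but not on all of $B$.

The inverse of the Dirichlet operator $-\divg(a\nabla\cdot)$ in $B$ has norm $O(r^2)$ on $L^\infty(B)$, by \cite[Theorem 8.16]{GT} and scaling. A Neumann series therefore gives $\varphi\in1+H_0^1(B)$ with $\divg(a\nabla\varphi)+\varphi=0$ and $\|\varphi-1\|_\infty=O(r^2)$. The function $v=u/\varphi$ satisfies
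\[
\divg(a\varphi^2\nabla v)=\divg\big(a(\varphi\nabla u-u\nabla\varphi)\big)=0 .
\]
For small $r$, a constant multiple of $a\varphi^2$ is the required coefficient.
\end{proof}

\section{Concluding remarks}

We have determined which pairs of isotropic fluids, and which pairs of nonmagnetic dielectrics, can confine a wave to a bounded set. In three dimensions, any difference in density or permittivity is enough. Hence neither isotropy nor low contrast can replace regularity in the theorems on absolute continuity, unique continuation and uniqueness in scattering.

The sets $\Omega$ that we obtain are only measurable. Some roughness is unavoidable, since unique continuation excludes perfectly trapped modes for finitely many smooth inclusions \cite{BCT}. Our results therefore say nothing about flat bands in crystals with smooth interfaces, or in planar crystals, where an eigenfunction could not have compact support. Two further questions are natural. The first is to find the exact regularity of a scalar coefficient at which unique continuation begins to hold. The second is to estimate the radiative loss of the designs obtained by stopping the construction at a finite length scale.

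\appendix

\section{Auxiliary proofs}

\subsection{Proof of Lemma~\ref{lem:segment}}\label{app:segment}

For $0<\theta<1$, every pair $(E,J)$ can be written uniquely as
\[
E=(1-\theta)E_1+\theta E_2,\qquad J=(1-\theta)a_1E_1+\theta a_2E_2 .
\]
Define the jumps $P=E_2-E_1$ and $Q=a_2E_2-a_1E_1$. Solving for them gives
\[
P=\frac{J-\oa E}{(a_2-a_1)\theta(1-\theta)},\qquad
Q=\frac{a_1a_2}{\ua}\,\frac{J-\ua E}{(a_2-a_1)\theta(1-\theta)} .
\]
Thus $(\theta,E,J)\in\U$ if and only if $P\cdot Q<0$. For fixed $\theta$, the map $(E,J)\mapsto(P,Q)$ is linear, with norm at most $C_1/(\theta(1-\theta))$ for some $C_1=C_1(a_1,a_2)\ge1$. Set $c_1=1/(8C_1)$.

Let $z\in\U$, and put $g=-P\cdot Q>0$ and $\mu=\max(|P|,|Q|)$, so that $g\le\mu^2$. Define
\[
(p,q)=\begin{cases}(P,\ Q+gP/\mu^2)&\text{if }|P|\ge|Q|,\\ (P+gQ/\mu^2,\ Q)&\text{otherwise}.\end{cases}
\]
Then $p\cdot q=0$ and $|(p,q)-(P,Q)|=g/\mu$.

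Let $|s|\le c_1\theta(1-\theta)$. Then $(\theta+s)(1-\theta-s)\ge\theta(1-\theta)/2$. The state $z+s(1,P,Q)$ has the same $E_1,E_2$ as $z$, and hence the same jumps. The jumps $(P_s,Q_s)$ of $z+s(1,p,q)$ therefore satisfy
\[
|(P_s,Q_s)-(P,Q)|\le\frac{2C_1|s|}{\theta(1-\theta)}\,\frac g\mu\le\frac{g}{4\mu}.
\]
Consequently, $P_s\cdot Q_s\le-g+g/2+g^2/(16\mu^2)<0$, as required. \qed

\subsection{Proof of Lemma~\ref{lem:embedding}}\label{app:embedding}

For $H>0$ and $\varrho\ge4H$, the map
\[
\Theta_\varrho(s,t)=\sqrt{\varrho^2+2\varrho t}\,\big(\cos(s/\varrho),\ \sin(s/\varrho)\big)
\]
embeds $(\R/2\pi\varrho\Z)\times[-H,H]$ into $\R^2$. It satisfies
\[
D\Theta_\varrho^\top D\Theta_\varrho=\operatorname{diag}\big(1+2t/\varrho,\ (1+2t/\varrho)^{-1}\big),\qquad |D^2\Theta_\varrho|\le C/\varrho .
\]
Hence it preserves area, and for fixed $H$ its metric distortion and second derivatives tend to zero as $\varrho\to\infty$.

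Apply $\Theta_{\varrho_1}$ to the pair $(x_1,t)$, leaving the other coordinates fixed, and denote the image pair by $(y_1,t^{(1)})$. The new coordinate $t^{(1)}$ is bounded. Next apply $\Theta_{\varrho_2}$ to $(x_2,t^{(1)})$, and continue up to $x_{d-1}$. Choose $\varrho_1,\dots,\varrho_{d-1}$ successively large, with $L_j=2\pi\varrho_j$ a multiple of $L$. The composition is a volume preserving embedding, and the chain rule gives the two bounds. \qed

\end{document}
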